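\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathsf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\tr}{tr}

\title[Resonances in 3D random dielectric structures]{Homogenization and delocalization of resonances in three-dimensional random dielectric structures}
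\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bouchitt\'e, Bourel and Manca derived the artificial magnetism of random arrays of parallel dielectric rods and left the three-dimensional case open. We treat the full Maxwell system for high-index balls with random centres, radii and permittivities. For lossy balls we prove almost sure homogenization. Unlike rods, the balls stay coupled in the limit, through a magnetic interaction of order $|x|^{-3}$. Our main result is that this coupling forbids Anderson localization of the resonances. For lossless balls whose parameters have a density, at all frequencies and however strong the disorder, the only square integrable resonance modes are those with no magnetic field outside the balls. The same proof shows that the Anderson model with dipolar hopping has no eigenvalue, for every absolutely continuous law of the potential, as predicted by Levitov.
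\end{abstract}
\maketitle

\section{Introduction}

\paragraph{Physical background}
Small inclusions of large permittivity resonate at wavelengths much longer than their size. The displacement currents circulating in them carry magnetic moments, so that a non-magnetic composite acquires an effective permeability \cite{OP}. This was proved for periodic rods in \cite{BF} and for periodic three-dimensional inclusions in \cite{BBF}. Bouchitt\'e, Bourel and Manca \cite{BBM} asked how disorder affects these resonances. They solved the problem for parallel rods and singled out the three-dimensional case as a challenge.

For rods, each inclusion resonates on its own in the limit. The same decoupling underlies the later theory of scalar high-contrast random media \cite{CCV,BDG}; see \cite{CT} for Anderson localization in that setting. It fails for Maxwell's equations in three dimensions, because a current in one ball creates a dipolar field in all the others. One must then ask whether disorder, which detunes the balls from each other, is able to trap a resonance.

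This is an old borderline case. Anderson's argument \cite{An} needs an interaction decaying faster than $|x|^{-3}$, and such interactions do give localization at strong disorder \cite{AM}; see \cite{JS1,JS2} for recent localization results with power-law hopping. Levitov \cite{Le} predicted, by counting resonant pairs, that dipolar interactions destroy localization at every disorder. Numerical studies find no localization of light for point dipoles \cite{SS} or for dielectric spheres \cite{YS}. Aizenman and Warzel \cite{AW} made resonance counting into a rigorous sufficient condition for continuous spectrum. Their condition requires a lower bound on tunnelling amplitudes at real energies, and for dipolar systems that bound is the main obstacle. We know of no published proof of Levitov's prediction.

\medskip
\paragraph{The random obstacle and its scaling}
Let $Y=(0,1)^3$ and $\delta>0$. The triples $\omega_j=(\theta_j,\rho_j,\eps_j)$, $j\in\Z^3$, are independent, with a common law $\mathbf p$ compactly supported in
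\[
\{(\theta,\rho,\eps)\in Y\times(0,\tfrac12)\times\C:\ \dist(\theta,\partial Y)\ge\rho+\delta\}.
\]
Put $D_j=j+B(\theta_j,\rho_j)$ and $D=\bigcup_jD_j$. Let $\mathcal B$ be a bounded Lipschitz domain with connected exterior. The obstacle $D_\eta$ is the union of the balls $\eta D_j$ such that $\eta(j+Y)\subset\mathcal B$. The permittivity $\eps_\eta$ equals $\eta^{-2}\eps_j$ in these balls and $1$ elsewhere.

\medskip
\paragraph{Diffraction and resonance problems}
Given an incident wave of wave number $k_0>0$, the total field solves
\begin{equation}\label{maxwell}
\curl E_\eta=ik_0H_\eta,\qquad \curl H_\eta=-ik_0\eps_\eta E_\eta\qquad\text{in }\R^3,
\end{equation}
and the diffracted field satisfies the Silver--M\"uller radiation condition. Magnifying by $1/\eta$ and letting $\eta\to0$ leads to the resonance problem of the microstructure: find $k>0$ and $H$, with $H,\curl H\in L^2(\R^3)^3$, such that
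\begin{equation}\label{resonance}
\Div H=0\ \text{ in }\R^3,\qquad \curl H=0\ \text{ outside }D,\qquad \curl\curl H=k^2\eps_jH\ \text{ in }D_j .
\end{equation}

\paragraph{Asymptotic issues}
We first find the limit of \eqref{maxwell}. We then decide whether \eqref{resonance} has solutions, which is the harder question.

The idea is as follows. If a localized resonance exists, a positive fraction of the balls can be tuned to a sharp resonance. Two such balls hybridize with a probability comparable to their effective coupling. One ball can hybridize with only boundedly many others, so the couplings must be nearly summable. At a complex frequency, however, homogenization gives couplings of order $|x|^{-3}$, which are not summable. The difficulty is to compare the two frequencies, since rare resonant regions might screen the interaction near the real axis. We exclude this by a Carleman formula, together with a polylogarithmic bound for the Green operator between tunable balls.

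\medskip
\paragraph{Outline}
The results are stated in Section~\ref{s.main}. Section~\ref{s.two} contains the two-scale analysis. Tunable sites are constructed in Section~\ref{s.frame}, and Section~\ref{s.est} gives two estimates on their couplings. Delocalization is proved in Section~\ref{s.proof}. Two general lemmas are left to the Appendix.

\section{The main results}\label{s.main}

\paragraph{Notations and probability space}
Our Hilbert spaces are complexifications of real ones. We write $u\cdot v$ for the bilinear product, $B^T$ for the transpose of an operator, and $\Im B=(B-B^*)/2i$. The open upper half-plane is $\C^+$.

The probability space is the product of the laws $\mathbf p$. Stationarity refers to the shifts of $\Z^3$, and the mean of a stationary field is $\langle f\rangle=\E\int_Yf$. The square integrable stationary vector fields are the orthogonal sum of $L^2_{\rm pot}$ (curl free, mean zero) and $L^2_{\rm sol}$ (divergence free); see \cite{JKO}. We denote by $\Pi_s$ the projection onto $L^2_{\rm sol}$, and by $\Pi$ the projection of $L^2(\R^3)^3$ onto divergence free fields.

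\medskip
\paragraph{Currents}
Let $X$ be the space of fields in $L^2(\R^3)^3$ that are divergence free in $\R^3$ and vanish outside the unit ball. Fix a bounded real operator $\M:X\to L^2(\R^3)^3$ such that $\M J$ vanishes outside the ball and $\curl\M J=J$ in $\R^3$. A translation and a unitary dilation identify $X$ with the currents in $D_j$ and give a right inverse $\M_j$ of $\curl$ on them. The currents in $D$ form the space $\mathcal H=\ell^2(\Z^3;X)$, on which we write again $\M=\bigoplus\M_j$.

The magnetic field of $J\in\mathcal H$ is $\Pi\M J$. The \emph{inductance operator}, and its analogue on stationary currents, are
\[
T=\M^*\Pi\M,\qquad T_s=\M^*\Pi_s\M .
\]
If $H$ solves \eqref{resonance} and $J=\curl H$, then $H=\Pi\M J$. Testing the last equation with $\M_jJ'$ gives
\begin{equation}\label{eigen}
TJ=k^{-2}\eps^{-1}J .
\end{equation}
A current in $X$ is \emph{silent} if its magnetic field vanishes outside the ball. We let $\mathsf R$ be the orthogonal projection of $X$ whose kernel consists of the silent currents.

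\medskip
\paragraph{Effective permittivity and permeability}
For $\xi\in\R^3$ we set
\begin{align}
\eps^\eff\xi\cdot\xi&=\min\big\{\langle|e|^2\rangle:\ e\in\xi+L^2_{\rm pot},\ e=0\text{ in }D\big\},\label{epseff}\\
\mu^\eff\xi&=\xi+\big\langle\M\,(k_0^{-2}\eps^{-1}-T_s)^{-1}\M^*\xi\big\rangle .\label{mueff}
\end{align}
The first tensor is real, symmetric and at least the identity. The second is an average over whole configurations, whereas for rods it is an average over a single inclusion.

\medskip
\paragraph{Homogenization result}
Let $\boldsymbol\eps,\boldsymbol\mu$ equal $\eps^\eff,\mu^\eff$ in $\mathcal B$ and the identity outside.

\begin{theorem}\label{t.hom}
Assume $\Im\eps>0$ on the support of $\mathbf p$. The diffraction problem
\begin{equation}\label{limit}
\curl E=ik_0\boldsymbol\mu H,\qquad\curl H=-ik_0\boldsymbol\eps E
\end{equation}
has a unique solution. Almost surely, $E_\eta\rightharpoonup E$ and $H_\eta\rightharpoonup\boldsymbol\mu H$ weakly in $L^2_{\rm loc}(\R^3)$. On compact subsets of $\R^3\setminus\overline{\mathcal B}$ the convergence is uniform with all derivatives.
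\end{theorem}

\paragraph{Delocalization results}
Our main theorem concerns lossless structures.

\begin{theorem}\label{t.main}
Assume that $\eps$ is real and positive on the support of $\mathbf p$, and that $\mathbf p$ has a density on $\R^5$. Then almost surely, for every $k>0$, every solution of \eqref{resonance} vanishes outside $D$.
\end{theorem}

The proof also applies to the lattice model of Anderson and Levitov.

\begin{theorem}\label{t.lattice}
Let $T$ be a bounded convolution operator on $\ell^2(\Z^d)$ with real even kernel. Assume that $T(j)\ge c|j|^{-d}$, with $c>0$, for all large $j$ in some open cone. Let $(t_j)$ be independent real variables with a common absolutely continuous law. Then almost surely $T+t$ has no eigenvalue.
\end{theorem}

This covers $T(j)=(1-3j_3^2/|j|^2)|j|^{-3}$ on $\Z^3$, which is bounded by Calder\'on--Zygmund theory. It does not cover the kernel $|j|^{-d}$, which defines an unbounded operator.

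\begin{remark}
Solutions vanishing outside $D$ do exist: a Dirichlet eigenfunction $\psi$ of a ball centred at $0$ gives $H=x\times\nabla\psi$. They do not interact with other balls and have no magnetic moment. By Theorem~\ref{t.main}, the current $\M_0^*\xi$ that a uniform field induces in one ball has a continuous spectral measure for $\eps^{1/2}T\eps^{1/2}$. By the RAGE theorem, this excitation leaves every bounded region in time average.
\end{remark}

\begin{remark}
Theorem~\ref{t.main} concerns the high-contrast limit \eqref{resonance}, not Maxwell's equations at a fixed contrast. We do not determine whether the continuous spectrum is singular or absolutely continuous, and we do not claim Theorem~\ref{t.hom} without losses.
\end{remark}

\section{Two-scale analysis of the diffraction problem}\label{s.two}

\subsection{The cell problem}
Let $\zeta=(\zeta_j)$ be a bounded stationary sequence of numbers, with $\Im\zeta_j$ of one sign and bounded away from $0$. Given $\xi\in\C^3$ and a stationary current $e$, we look for stationary $H,J$ with
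\begin{equation}\label{cell}
H\in L^2_{\rm sol},\qquad H-\M J\in\xi+L^2_{\rm pot},\qquad \zeta J=\M^*H-e .
\end{equation}
The first two conditions say that $H=\xi+\Pi_s\M J$. Hence the unique solution is
\[
J=J^\xi+(T_s-\zeta)^{-1}e,\qquad J^\xi:=(\zeta-T_s)^{-1}\M^*\xi .
\]
Put $H^\xi=\xi+\Pi_s\M J^\xi$ and $\mu\xi=\langle H^\xi\rangle$. By symmetry of the resolvent,
\begin{equation}\label{meanH}
\langle H\rangle=\mu\xi+\mathbf m,\qquad\text{where }\ \mathbf m\cdot\xi'=-\langle e\cdot J^{\xi'}\rangle\ \text{ for all }\xi' .
\end{equation}
The current $\M_j^*\xi$ equals $\frac12\xi\times(x-j-\theta_j)$ in $D_j$, so $J^\xi\ne0$ for $\xi\neq0$. Since $\Im(\bar\xi\cdot\mu\xi)=-\langle\Im\zeta\,|J^\xi|^2\rangle$, the matrix $\Im\mu$ is definite. For $\zeta=k_0^{-2}\eps^{-1}$ with $\Im\eps>0$ we get $\mu=\mu^\eff$ and $\Im\mu^\eff>0$.

We use two-scale convergence along a typical realization \cite{ZP,BBM}, and recall its standard properties. A bounded sequence $u_\eta$ in $L^2$ has a subsequence with a two-scale limit $u_0(x,\cdot)$, whose mean is the weak limit. If $\eta\curl u_\eta\to0$ in $L^2$, then $u_0-\langle u_0\rangle\in L^2_{\rm pot}$. If $\Div u_\eta=0$, then $u_0\in L^2_{\rm sol}$. Finally, bounded stationary operators acting cell by cell, such as $\M$, $\M^*$ and $\zeta$, commute with the limit. Indeed, the slow factor of a test function may be frozen on each cell, and the operator moved onto the stationary factor.

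\subsection{Proof of Theorem \ref{t.hom}}
As in \cite{BBM,BBF}, we first assume an energy bound and then prove it by contradiction.

\emph{Step 1: reduction to currents.} Suppose that the incident wave is multiplied by $c_\eta\to c$, and that $(E_\eta,H_\eta)$ is bounded in $L^2(B)$ for a ball $B\supset\overline{\mathcal B}$. By interior regularity and the Stratton--Chu formula, a subsequence converges smoothly outside $\overline{\mathcal B}$, and the radiation condition passes to the limit. Poynting's identity gives
\begin{equation}\label{poynting}
\Big|\int_B\eps_\eta|E_\eta|^2-|H_\eta|^2\Big|\le\frac1{k_0}\int_{\partial B}|E_\eta||H_\eta|\le C .
\end{equation}
The imaginary part shows that $\|E_\eta\|_{L^2(D_\eta)}\le C\eta$. In each ball use the orthogonal decomposition
\[
-ik_0\eps_\eta E_\eta=\eta^{-1}J_\eta-ik_0\nabla\varphi_\eta ,
\]
where $J_\eta$ is a current and $\varphi_\eta$ has mean zero. Then $\|J_\eta\|\le C\eta^{-1}\|E_\eta\|_{L^2(D_\eta)}\le C$.

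Let $d_\eta$ equal $\nabla\varphi_\eta$ in $D_\eta$ and $E_\eta$ elsewhere. It is divergence free. Testing it against an extension of $\bar\varphi_\eta$ supported in the cell bounds $\|\nabla\varphi_\eta\|$ by the norm of $E_\eta$ in the rest of the cell. So $d_\eta$ is bounded in $L^2(B)$.

Let $\M_\eta$ be the rescaled operator, with $\eta\curl\M_\eta J=J$. With $\zeta=k_0^{-2}\eps^{-1}$ we have
\begin{equation}\label{reduced}
\Div H_\eta=0,\qquad\curl(H_\eta-\M_\eta J_\eta)=-ik_0d_\eta,\qquad\zeta J_\eta=\M_\eta^*H_\eta .
\end{equation}
The last relation is the first equation of \eqref{maxwell} tested with $\M_\eta J'$.

\emph{Step 2: the limit.} Let $E$ and $H$ be weak limits of $E_\eta$ and $H_\eta-\M_\eta J_\eta$, and denote two-scale limits by the index $0$. By \eqref{reduced}, for $x\in\mathcal B$ the pair $(H_0,J_0)$ solves \eqref{cell} with $\xi=H(x)$ and $e=0$. Thus $\langle H_0\rangle=\mu^\eff H$.

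Next, $E_0\in E+L^2_{\rm pot}$ vanishes in $D$, and outside $D$ it agrees with $d_0\in L^2_{\rm sol}$. It is therefore orthogonal to the fields of $L^2_{\rm pot}$ that vanish in $D$. So $E_0=e^{E}$, where $e^\xi$ is the minimizer in \eqref{epseff}, extended linearly to complex $\xi$. Hence
\[
\langle d_0\rangle\cdot\xi=\langle d_0\cdot e^\xi\rangle=\langle e^E\cdot e^\xi\rangle=\eps^\eff E\cdot\xi ,
\]
and $(E,H)$ solves \eqref{limit}. If the incident wave is zero, Poynting's identity, the inequality $\Im\mu^\eff>0$ and Rellich's lemma give $H=0$ inside and outside $\mathcal B$. Then $E=0$. This proves uniqueness.

\emph{Step 3: the bound.} If it fails, normalization gives solutions of norm one in $L^2(B)$ with $c=0$. Their limit is zero, so the boundary term in \eqref{poynting} tends to zero. The imaginary part gives $\int_{D_\eta}|\eps_\eta||E_\eta|^2\to0$, hence $J_\eta\to0$ strongly. The div--curl lemma, applied to $H_\eta-\M_\eta J_\eta$ and $\bar H_\eta$, gives $H_\eta\to0$ in $L^2(B)$. The real part of \eqref{poynting} then gives $E_\eta\to0$ in $L^2(B)$, a contradiction. \qed

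\subsection{Long-range coupling at a complex frequency}
From now on the dielectric structure is that of Theorem~\ref{t.main}. For $z\in\C^+$ put $\zeta_j=z/\eps_j$ and $G(z)=(T-\zeta)^{-1}$, with blocks $G_{jl}$ acting on $X$. For $f_1,f_2\in C_c^\infty(\R^d)$ and a bounded sequence $e=(e_j)$ in $X$, set
\begin{equation}\label{FR}
F_R(z,e)=R^{-d}\sum_{j,l}f_1(j/R)\,f_2(l/R)\ e_j\cdot G_{jl}(z)e_l .
\end{equation}
Here $d=3$; the same notation will serve for the lattice model.

\begin{proposition}\label{p.far}
Let $e$ be bounded and stationary, with $\langle e\cdot J^\xi\rangle\ne0$ for some $\xi$. There are $f_1,f_2$ with disjoint supports such that $F_R(z,e)$ converges almost surely to a nonzero constant as $R\to\infty$.
\end{proposition}

\begin{proof}
Rescale the current $G(z)(f_2(\cdot/R)e)$ and its magnetic field by $\eta=1/R$. They are bounded in $L^2(\R^3)$. They satisfy \eqref{reduced} with $d_\eta=0$ and with the extra term $-f_2e$ in the last equation. Their two-scale limit solves \eqref{cell} with $\xi=H(x)$ and source $f_2(x)e$. By \eqref{meanH}, $H\in L^2$ satisfies $\curl H=0$ and $\Div(\mu H+f_2\mathbf m)=0$, which determines it. For disjoint supports,
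\[
F_R\to-\int f_1\,\mathbf m\cdot H=\frac1{(2\pi)^3}\int\hat f_1(-k)\,\hat f_2(k)\,\frac{(\mathbf m\cdot k)^2}{k\cdot\mu k}\,dk .
\]
If this vanished for all such $f_1,f_2$, the multiplier would be a bounded polynomial, hence constant. But it is continuous for $k\ne0$, it vanishes for $k$ orthogonal to $\Re\mathbf m$ and $\Im\mathbf m$, and it is not identically zero because $\mathbf m\ne0$.
\end{proof}

\section{Stochastic framework for the resonances}\label{s.frame}

\subsection{The Green operator}
We treat both models together, on $\mathcal H=\ell^2(\Z^d;X)$:
\[
\begin{array}{lllll}
\text{dielectric:}&t_j=1/\eps_j,&\zeta(z,t)=zt,&a_j=t_j,&A=a^{-1/2}Ta^{-1/2};\\
\text{lattice:}&X=\C,\ \mathsf R=1,&\zeta(z,t)=z-t,&a_j=1,&A=T+t .
\end{array}
\]
Write $\zeta_j=\zeta(z,t_j)$. Let $\nu_j$ be the conditional law of $t_j$ given the centres and radii; it has a density. A \emph{mode} is a nonzero $\phi\in\mathcal H$ with $T\phi=\zeta(\lambda,t)\phi$ for some real $\lambda$. In the dielectric case $\lambda>0$, since $T$ is positive and injective. By \eqref{eigen} and stationarity, Theorems \ref{t.main} and \ref{t.lattice} follow once we refute the hypothesis
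\begin{equation}\label{absurd}
\text{with positive probability there is a mode with }\mathsf R\phi_0\ne0 .
\end{equation}

For $z=\lambda+ih\in\C^+$, the operator $G=(T-\zeta)^{-1}=a^{-1/2}(A-z)^{-1}a^{-1/2}$ satisfies
\begin{equation}\label{ward}
G^T=G,\quad\|G\|\le C/h,\quad\Im G=h\,G^*aG,\quad G(z)-G(z')=(z-z')G(z)aG(z') .
\end{equation}
Let $\iota_j:X\to\mathcal H$ be the inclusion at site $j$, and let $G^{(j)}$ be the Green operator with that site deleted. The operators
\[
\Gamma_j=(1-\iota_j\iota_j^*)T\iota_j,\qquad\Psi_j=G^{(j)}\Gamma_j,\qquad\Phi_j=\iota_j-\Psi_j,\qquad\Sigma_j=T_{jj}-\Gamma_j^*\Psi_j
\]
do not depend on $t_j$, and $\Im\Sigma_j\le0$. Block inversion gives
\begin{equation}\label{schur}
G_{jj}=(\Sigma_j-\zeta_j)^{-1},\qquad G=G^{(j)}+\Phi_jG_{jj}\Phi_j^T,\qquad G\iota_j=\Phi_jG_{jj}.
\end{equation}
With $s_k$ denoting singular values,
\begin{equation}\label{sing}
\|T\iota_j\|_\HS\le C,\qquad s_k(\Gamma_j)\le Ce^{-c\sqrt k}.
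\end{equation}
This is trivial on the lattice. For balls, $T_{jj}$ is a compression of the kernel $1/(4\pi|x-y|)$. Also $\Gamma_j^*$ factors through the restriction of harmonic fields from a ball of radius $\rho_j+\delta$ to $D_j$, and expansion in spherical harmonics gives the second bound.

In the dielectric case $z$ will stay in a bounded set away from $0$. Then there is an operator $L$, independent of $z$, with
\begin{equation}\label{L}
\|L\|_\HS\le1,\qquad\|G_{l0}(z)\|\le C\|\iota_l^*(A-z)^{-1}L\|_\HS\quad(l\ne0).
\end{equation}
On the lattice take $L=\iota_0$. For balls take a multiple of $a^{-1/2}T\iota_0$ and use $\zeta_0G\iota_0=GT\iota_0-\iota_0$.

\subsection{Tunable sites}
Fix a circle $\mathcal C\subset\C$ and a constant $M$.

\begin{definition}\label{d.tun}
The site $j$ is \emph{tunable} at $z=\lambda+ih$ if $\|(\Sigma_j(z)-w)^{-1}\|\le M$ for $w\in\mathcal C$ and, with $P_j=P_j(z)$ the Riesz projection of $\Sigma_j(z)$ for $\mathcal C$:
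\begin{enumerate}
\item[i)] $\operatorname{rank}P_j\le M$, $\|\mathsf RP_j\|\ge1/M$, and $\Sigma_jP_j=\sigma_jP_j$ for a number $\sigma_j=\sigma_j(z)$;
\item[ii)] $\|\Sigma_j\|\le M$ and $h\|\Psi_j\|_\HS^2\le M$;
\item[iii)] there is a real $t_j^*$ with $|\sigma_j-\zeta(z,t_j^*)|\le Mh$ and $\nu_j([t_j^*+\Delta,t_j^*+2\Delta])\ge\Delta/M$ for $0<\Delta\le1/M$;
\item[iv)] $|\zeta_j|$, $\|G_{jj}\|$ and $\|(T_{jj}-\zeta_j)^{-1}\|$ are at most $M$.
\end{enumerate}
\end{definition}

Thus the site is off resonance, but moving $t_j$ to $t_j^*$ makes it sharply resonant. Given a compact interval $I$ and $h_0>0$, let $K_j$ be the set of $\lambda\in I$ such that $j$ is tunable throughout the triangle
\[
\{\lambda'+ih:\ |\lambda'-\lambda|<3h,\ h<h_0\}.
\]
Let $U_j$ be the union of the triangles with vertex in $K_j$. The sets $K_j$ are closed and stationary, and $P_j,\sigma_j$ are holomorphic in $U_j$.

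\begin{proposition}\label{p.tun}
Under \eqref{absurd}, one can choose $\mathcal C,M,I,h_0$ so that $\E|K_0|>0$, with $I\subset(0,\infty)$ in the dielectric case.
\end{proposition}

\begin{proof}
We use spectral averaging, as in \cite{SW}, and drop the index $0$ from $\Sigma,\Psi,P$. Freeze all variables but $t_0$, in such a way that the values of $t_0$ giving a mode as in \eqref{absurd} have positive $\nu_0$-measure. Keep only the values that are Lebesgue points where the density of $\nu_0$ is positive. Let $\mathcal S$ be the set of eigenvalues $\lambda$ of all these modes.

For bounded $B$ with $\Im B\le0$ one has $\int\Im(B-t)^{-1}dt\le\pi$, the integral being over real $t$ outside the spectrum. Apply this to $G_{00}=(\Sigma-z+t_0)^{-1}$ on the lattice. For balls apply it to $zG_{00}=(\Sigma/z-t_0)^{-1}$, whose imaginary part is nonnegative because $A\ge0$. It follows that the $t_0$-averages of the spectral measures at site $0$ are absolutely continuous. Hence $\mathcal S$ is not a null set.

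For almost every $\lambda$, the quantity $h\|\Psi\|_\HS^2$ is bounded in the triangle over $\lambda$, by Fatou's theorem. For almost every $\lambda$, $\Sigma(z)$ also has an angular limit $\Sigma(\lambda)$ in norm; this holds for any resolvent placed between two Hilbert--Schmidt operators \cite[\S6.1]{Ya}. Remove the exceptional points from $\mathcal S$.

Take $\lambda\in\mathcal S$, the corresponding value $t^*$ of $t_0$, and a real mode $\phi$ with $\mathsf R\phi_0\ne0$. Put $e=\phi_0$, $\phi'=\phi-\iota_0e$ and $\sigma^*=\zeta(\lambda,t^*)$. The mode equation gives
\[
\Psi(z)e=-\phi'-(z-\lambda)G^{(0)}(z)a\phi',\qquad(\Sigma(z)-\sigma^*)e=(z-\lambda)\Psi(z)^Ta\phi' .
\]
In the triangle over $\lambda$ we therefore have
\begin{equation}\label{quasi}
(\Sigma-\sigma^*)e=O(\sqrt h),\qquad e\cdot(\Sigma-\sigma^*)e=O(h).
\end{equation}
So $\sigma^*$ is a real eigenvalue of the compact operator $\Sigma(\lambda)$, nonzero in the dielectric case. It is isolated and of finite multiplicity. It is semisimple because $\Im\Sigma(\lambda)\le0$.

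Choose a circle with rational centre and radius that separates $\sigma^*$ from the rest of the spectrum. For large $M$, the bounds of Definition~\ref{d.tun} that involve neither $\sigma_0$ nor $t_0$ hold in the triangle of height $1/M$. By countability, the same circle and the same $M$ serve on a non-null set $\mathcal S'\subset\mathcal S$ of diameter less than $1/M$.

The triangles over $\mathcal S'$ form a simply connected Lipschitz domain. There, put $\sigma=\tr(\Sigma P)/\tr P$. The bounded holomorphic function $(\Sigma-\sigma)P$ has limit zero at the points of $\mathcal S'$. By Privalov's uniqueness theorem it vanishes identically, which gives i). By \eqref{quasi}, $(1-P)e=O(\sqrt h)$, and so
\[
(\sigma-\sigma^*)\,e\cdot Pe=e\cdot(\Sigma-\sigma^*)e-(1-P)e\cdot(\Sigma-\sigma^*)e=O(h).
\]
After increasing $M$, conditions i)--iii) thus hold over a closed set of positive measure. For almost every $\lambda$ in it, iv) holds near $\lambda$, with some $M$, for all but countably many $t_0$. Fubini's theorem and countability finish the proof.
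\end{proof}

We assume \eqref{absurd} from now on and fix $\mathcal C$ and $M$. Constants $C,c$ may depend on them. By decreasing $h_0$ and subdividing $I$, we may take $h_0$ as small as needed and $|I|\le h_0/4$. Put
\[
P_j^\perp=1-P_j,\qquad\Theta_j=P_j+\sqrt h\,P_j^\perp .
\]
These operators are bounded, equal to their transposes, and commute with $G_{jj}$.

\begin{lemma}\label{l.loc}
For $z\in U_j$:
\begin{enumerate}
\item[a)] $\Sigma_j-w$ has an inverse of norm at most $C$ on $\Ran P_j^\perp$ when $|w-\sigma_j|\le c$;
\item[b)] $\|G\iota_jP_j\|_\HS\le C$, and $\|G\iota_j\|^2+\sum_{l\ne j}\|G_{lj}\|_\HS^2\le C/h$;
\item[c)] $\|\Theta_j^*\Theta_j^{-1}\|\le C$;
\item[d)] $|\partial_z\sigma_j|\le C$ and $\|\partial_zP_j\|\le C/\sqrt h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) follows from the maximum principle inside $\mathcal C$ and a Neumann series.

Next, $G_{jj}P_j=gP_j$ with $g=(\sigma_j-\zeta_j)^{-1}$, where $c\le|g|\le C$ and $|\Im g|\le Ch$. Then b) follows from \eqref{ward}, \eqref{schur} and ii).

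By b) and \eqref{ward}, $(\Im G_{jj})P_j=O(\sqrt h)$. Taking complex conjugates gives $(G_{jj}-g)\bar P_j=O(\sqrt h)$. By a), $P_j^\perp\bar P_j=O(\sqrt h)$. Transposing gives c), as $\Theta_j^*=\bar\Theta_j$.

Finally, $\partial_z\Sigma_j=-\Psi_j^Ta\Psi_j$, and $\Psi_jP_j$ is bounded by b). Differentiate $\Sigma_jP_j=\sigma_jP_j$ and multiply on the left by $P_j$, then by $P_j^\perp$. This bounds $\partial_z\sigma_j$ and $P_j^\perp\partial_zP_j$. Since $\partial_zP_j$ is the sum of the latter and its transpose, d) follows.
\end{proof}

\subsection{Tunable balls feel a uniform field}
In principle the surroundings of a ball could cancel its magnetic moment exactly. The randomness of the geometry prevents this. Here $J^\xi,H^\xi$ are the cell solutions for $\zeta=z/\eps$.

\begin{proposition}\label{p.moment}
In the dielectric case, for almost every $z\in\C^+$, the following holds almost surely: if site $0$ is tunable at $z$, then $P_0J_0^\xi\ne0$ for some $\xi$.
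\end{proposition}

\begin{proof}
\emph{Step 1: choice of $z$.} The fields $H^\xi$ are harmonic outside the balls, in particular within distance $\delta$ of $\Z^3$. The matrix $\xi\mapsto H^\xi(0)$ is holomorphic in $z$ with values in $L^2(\PP)$, and tends to the identity as $z\to i\infty$. It has a version holomorphic for almost every realization. Hence for almost every $z$ it is almost surely invertible. Fix such a $z$. By ergodicity, there is almost surely an unbounded sequence of lattice points along which the matrices $\xi\mapsto H^\xi(x)$ have bounded inverses.

\emph{Step 2: dependence on one ball.} For $l\ne0$ put
\[
J^\circ=J^\xi-\Phi_lJ_l^\xi,\qquad H^\circ=H^\xi-\Pi\M\Phi_lJ^\xi_l,\qquad\mathsf H=\Pi\M G^{(l)}\iota_0 .
\]
None of these depends on $\omega_l$. This is clear for $\mathsf H$. For the other two, replace $\Pi$ and $\Pi_s$ by $1+\nabla(\kappa-\Delta)^{-1}\Div$ with $\kappa>0$. The interaction then decays exponentially, so by the Combes--Thomas argument the equations have unique bounded solutions. The current $J^\circ$ is the bounded solution with ball $l$ deleted, and $H^\circ$ is its total field. As $\kappa\to0$ the regularized operator converges strongly to $\Pi$ on $L^2$ and to $\Pi_s$ on stationary fields, which proves the claim.

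The equation at site $l$ reads $J_l^\xi=-G_{ll}\M_l^*H^\circ$. With \eqref{schur} this gives
\begin{equation}\label{oneball}
G_{00}=G_{00}^{(l)}+(\M_l^*\mathsf H)^TG_{ll}\M_l^*\mathsf H,\qquad J_0^\xi=J_0^\circ+(\M_l^*\mathsf H)^TG_{ll}\M_l^*H^\circ .
\end{equation}
Let $\omega_l=(\theta,\rho,\eps)$ range over the connected open set where $0<\rho<\dist(\theta,\partial Y)$ and $\eps$ lies in a relatively compact interval of $(0,\infty)$ containing its support. Fields created by the other balls are harmonic in $l+Y$. So the right sides of \eqref{oneball} are real analytic in $\omega_l$.

Moreover $\mathsf H=\Pi\M(G\iota_0-\Phi_lG_{l0})$, where $\Pi\M G\iota_0$ is compact and $\|G_{l0}\|\to0$ as $l\to\infty$. Hence $\|1_{l+Y}\mathsf H\|\to0$. For distant $l$, the operator $\Sigma_0=\zeta_0+G_{00}^{-1}$ thus varies arbitrarily little over the whole parameter set, and $P_0$ is real analytic on it.

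\emph{Step 3: shrinking that ball.} Suppose the proposition fails on an event of positive probability. Take a typical point of this event and a distant $l$. The identities
\[
\Sigma_0P_0=\frac{\tr(\Sigma_0P_0)}{\tr P_0}\,P_0,\qquad P_0J_0^\xi=0\quad\text{for all }\xi
\]
hold for a set of $\omega_l$ of positive measure, hence on the whole parameter set.

Let $\rho\to0$ with the centre $x=l+\theta$ fixed. Then $G_{ll}\to-1/\zeta_l$, and the last terms in \eqref{oneball} are
\[
\alpha\,\mathsf H(x)^T\mathsf H(x)+o(\alpha)\quad\text{and}\quad\alpha\,\mathsf H(x)^TH^\circ(x)+o(\alpha),\qquad\alpha=-\frac{2\pi\rho^5}{15\,\zeta_l}.
\]
The projection $P_0$ tends to an eigenprojection $P^\circ$ of $G_{00}^{(l)}$. For $e\in\Ran P^\circ$, first order perturbation theory gives $P_0e=e+\alpha B\,\mathsf H(x)^T\mathsf H(x)e+o(\alpha)$, with $B$ bounded and independent of $x$. The term of order $\alpha$ in $P_0e\cdot J_0^\xi=0$ is
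\[
\mathsf H(x)e\cdot\tilde H^\xi(x)=0,\qquad\tilde H^\xi:=H^\circ+\mathsf HB^TJ_0^\circ .
\]
This holds for $x\in l+Y$. By analyticity it holds in the connected exterior of the balls $D_j$, $j\ne l$.

Now $\tilde H^\xi-H^\xi$ is square integrable and harmonic near $\Z^3$, so it tends to zero along $\Z^3$. By Step 1, the analytic matrix $\xi\mapsto\tilde H^\xi(x)$ is invertible somewhere. Therefore $\mathsf He$ vanishes outside the balls.

The restriction of $\mathsf He$ to $D_0$ is then the magnetic field of $G^{(l)}_{00}e$, a nonzero multiple of $e$. So $e$ is silent, and $\Sigma_0e=T_{00}e$ for every $\omega_l$. Hence $\Ran P^\circ\subset\Ran P_0$, with equality because the ranks agree. This gives $\mathsf RP_0=0$, contrary to tunability.
\end{proof}

\section{Resonant effects between tunable sites}\label{s.est}

For $z=\lambda+ih$ put $Z_{jl}=\Theta_jG_{jl}\Theta_l$ if $z\in U_j\cap U_l$, and $Z_{jl}=0$ otherwise. Set
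\[
\varphi(r)=\min(r,r^2/h),\qquad\Xi_j(z)=\sum_l\varphi(\|Z_{jl}\|).
\]
We shall replace some $t_j$ by independent samples $t_j'$ from $\nu_j$. This preserves the law of the medium. A prime refers to the new medium, $\E'$ is expectation over the $t_j'$, and $s_j=\zeta_j'-\zeta_j$.

\subsection{Resonant pairs}
Couplings of order $|j-l|^{-d}$ would make $\Xi_0$ of order $\log(1/h)$. Under \eqref{absurd} it is smaller.

\begin{proposition}\label{p.pairs}
For $h\le h_0/2$ we have $\int\E\,\Xi_0(\lambda+ih)\,d\lambda\le C\sqrt{\log(1/h)}$.
\end{proposition}

For $l\ne0$ and $z\in U_0\cap U_l$ write
\[
r=\|P_0G_{0l}P_l\|,\qquad\beta=\|G_{0l}P_l\|+\|G_{l0}P_0\|,
\]
so that $r\le C\beta$. Call $l$ \emph{exceptional} at $z$ if $\|G_{0l}\|>c_0$ or $\beta^2>h$, where $c_0$ is a small constant. Lemma~\ref{l.loc} b) and stationarity give
\begin{equation}\label{exc}
\E\sum_l\beta^2\le C,\qquad\E\,\#\{l\text{ exceptional at }z\}\le C/h .
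\end{equation}

\begin{lemma}\label{l.two}
There is a constant $C_0$ with the following property. Let $z=\lambda+ih\in U_0\cap U_l$, $r=r(z)\le h_0$ and $\Delta=C_0\max(h,r)$. Let $z_i=\lambda+ih_i$, where $h\le h_1\le h_2<h_0$ and $h_1\le\Delta$. Suppose that $l$ is not exceptional at $z_2$. If $t_j'\in t_j^*(z)+[\Delta,2\Delta]$ for $j=0,l$, then
\begin{equation}\label{two}
\Delta\|G'_{0l}(z_1)\|\ \ge\ c\,\frac r\Delta-C\,\frac{\sqrt{h_2}}{h_1}\,\beta(z)-C\,\frac{h_1-h}\Delta .
\end{equation}
\end{lemma}

\begin{proof}
Put $\iota=(\iota_0,\iota_l)$, $P=P_0\oplus P_l$, $s=s_0\oplus s_l$ and $\mathsf g=\iota^*G\iota$. Then
\begin{equation}\label{move}
(T-\zeta')G\iota=\iota(1-s\mathsf g).
\end{equation}

We first work at $z_2$. The diagonal blocks of $1-s\mathsf g$ are $G_{jj}(\Sigma_j-\zeta_j')$. They have bounded inverses on $\Ran P_j^\perp$, by Lemma~\ref{l.loc} a), d) and the smallness of $h_0$. So \eqref{move} shows that $\alpha_2=\|G'(z_2)\iota P^\perp(z_2)\|$ satisfies
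\[
c\,\alpha_2\le\|G(z_2)\iota\|+\alpha_2\|G_{0l}(z_2)\|+\beta(z_2)/h_2 .
\]
For small $c_0$ this gives $\alpha_2\le C/\sqrt{h_2}$. We also have $\|P(z)-P(z_2)\|\le C\sqrt{h_2}$ and, by \eqref{ward}, $\|G'(z_1)v\|\le C(h_2/h_1)\|G'(z_2)v\|$. Hence
\[
\alpha:=\|G'(z_1)\iota P^\perp(z)\|\le C\sqrt{h_2}/h_1 .
\]

From now on $G'=G'(z_1)$ and everything else is taken at $z$. Let $\mathcal K=P(1-s\mathsf g)P$, acting on $\Ran P$. Its diagonal entries are the numbers $(\sigma_j-\zeta_j')/(\sigma_j-\zeta_j)$, of size $\Delta$ when $C_0$ is large. Its off-diagonal blocks have size $r$, since $c\le|s_j|\le C$. A Neumann series gives
\[
\|\mathcal K^{-1}\|\le C/\Delta,\qquad\|(\mathcal K^{-1})_{0l}\|\ge cr/\Delta^2 .
\]
The operator $F=G\iota P$ has bounded norm, and \eqref{move} yields
\[
G'\iota\mathcal K=F+(z_1-z)G'a'F+G'\iota P^\perp s\mathsf gP .
\]
The last term has norm at most $C\alpha\beta$. Thus $G'\iota P$, and its transpose $P\iota^*G'$, have norm at most $C(1+\alpha\beta)/\Delta$. Multiplying the identity by $P\iota^*$ now gives
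\[
P\iota^*G'\iota P=\big[P\mathsf gP+O\big(\alpha\beta+(h_1-h)/\Delta\big)\big]\mathcal K^{-1}.
\]
Since $P\mathsf gP\mathcal K^{-1}=s^{-1}(\mathcal K^{-1}-P)$, the $(0,l)$ block gives \eqref{two}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.pairs}]
We have $\|Z_{00}\|\le C$ and $\|Z_{0l}\|\le C(r+\sqrt h\beta+h\|G_{0l}\|)$. By \eqref{exc} and Lemma~\ref{l.loc} b), it suffices to bound $\int\E\sum_l\varphi(r)\,d\lambda$.

Put $\kappa=\sqrt{\log(1/h)}$ and fix constants $1\ll C_1\ll C_2$. The pairs with $r\le C_2\kappa\beta^2$ contribute at most $C\kappa$. For the other pairs $\kappa r\le C/C_2<h_0$. In Lemma~\ref{l.two}, the condition on $(t_0',t_l')$ has probability at least $c\Delta^2$.

\emph{Pairs with $r\le C_1h$.} Those exceptional at $z$ contribute at most $C$, by \eqref{exc}. For the others use \eqref{two} with $h_1=h_2=h$. It gives $r\le Ch^2\|G'_{0l}\|+C\sqrt h\beta$ with probability at least $ch^2$. Hence
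\[
r^2/h\le Ch\,\E'\|G'_{0l}(z)\|^2+C\beta^2 .
\]
By \eqref{L}, $\int h\sum_{l\ne0}\|G_{0l}\|^2d\lambda\le C$. So these pairs contribute at most $C$.

\emph{Pairs with $r>C_1h$.} Choose $h_1\in\{h,2h,4h,\dots\}$ with $r/(2C_1)<h_1\le r/C_1$, and put $h_2=\kappa h_1$. For each of the $O(\kappa^2)$ values of $h_1$, the pairs exceptional at $z_2$ contribute at most $Ch_1/h_2=C/\kappa$. Their total is at most $C\kappa$.

For the remaining pairs, both error terms in \eqref{two} are small compared with $cr/\Delta=c/C_0$. By \eqref{L} there is a constant $\gamma>0$ such that
\[
h_1\|\iota_l^*(A'-z_1)^{-1}L'\|_\HS\ge\gamma\qquad\text{with probability at least }ch_1^2 .
\]
Fix the medium and $l$. To each remaining $\lambda$ attach the interval of centre $\lambda$ and radius $2h_1/\gamma$. Select a maximal disjoint family of these intervals, taking longer ones first. Every interval meets a selected one that is at least as long. Therefore, integrating over the remaining $\lambda$,
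\[
\int r\,d\lambda\le C\sum_{\rm selected}h_1^2\le C\,\E'n_l(A',L'),
\]
with $n_l$ as in Lemma~\ref{l.count}. The expectation of the right side is $C\,\E\,n_l(A,L)$. Its sum over $l$ is bounded, by that lemma.
\end{proof}

\subsection{Collective resonances}
For a set $V$ of sites write $Z_V=(Z_{jl})_{j,l\in V}$. The trivial bound is $\|Z_V\|\le C/h$. After a few sites are discarded, it can be replaced by a power of a logarithm.

\begin{proposition}\label{p.norm}
There is an absolute constant $b$ with the following property. Fix $C_*$ and let $n$ be large. Let $Q$ be a set of $N\le e^{C_*n}$ sites, and let $z=\lambda+ih$ with $e^{-C_*n}\le h\le h_0/2$. With probability at least $1-n^{-2}$, the set
\[
V_0=\{j\in Q:\ z\in U_j,\ \Xi_j(z)\le n^3\}
\]
has a subset $V$ with $|V_0\setminus V|\le CN/n^2$ and $\|Z_V\|\le n^b$.
\end{proposition}

Let $Z_V^{\rm off}$ be $Z_V$ with its diagonal blocks removed. In the identity $\Im G=hG^*aG$, estimate the diagonal blocks by Lemma~\ref{l.loc} b) and the others by c). This gives
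\begin{equation}\label{bessel}
\|G\Theta1_V\|^2\le C\big(1+\|Z_V^{\rm off}\|/h\big).
\end{equation}
Let $\mathfrak n(V)$ be the norm of the bilinear form $v'\cdot Gv$ on $\bigoplus_{j\in V}\Ran P_j$. Then $\|Z_V\|\le C\mathfrak n(V)+C\sqrt h\|G\Theta1_V\|$, and so
\begin{equation}\label{ZV}
\|Z_V\|\le C(1+\mathfrak n(V)).
\end{equation}

\begin{lemma}\label{l.half}
Let $n^{b-1}\le\Lambda\le C/h$. With probability at least $1-e^{-n}$,
\begin{equation}\label{cut}
\sum_{j\in V}|P_j(Gv)_j|\le n^{-3}\Lambda N
\end{equation}
for all $V\subset V_0$ with $\mathfrak n(V)\le\Lambda$ and all $v\in\bigoplus_{j\in V}\Ran P_j$ with $\sup|v_j|\le1$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p.norm}]
We use Grothendieck's theorem \cite{Pi}: a bilinear form of norm $1$ on finite-dimensional $\ell^\infty\times\ell^\infty$ has norm at most an absolute constant on $\ell^2(\pi')\times\ell^2(\pi)$, for some probability vectors $\pi',\pi$.

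Suppose $\mathfrak n(V)\le\Lambda$ and \eqref{cut} holds. In orthonormal bases of the spaces $\Ran P_j$ we obtain
\[
|v'\cdot Gv|\le C'n^{-3}\Lambda N\,\|v'\|_{\ell^2(\pi')}\|v\|_{\ell^2(\pi)} .
\]
Discard the sites having a coordinate where $\pi$ or $\pi'$ exceeds $n^3/(2C'N)$. There are at most $4C'N/n^3$ of them, and the remaining set has $\mathfrak n\le\Lambda/2$. (This selection device is that of \cite{BT}.) Starting from $V_0$ and $\Lambda=C/h$, we reach $\mathfrak n(V)\le n^{b-1}$ in $O(n)$ steps. Now use \eqref{ZV}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.half}]
We condition on the centres and radii. We write $x\lesssim y$ if $x\le Cn^ky$ with an absolute exponent $k$, independent of $b$. For large $b$, such factors are negligible against the powers of $\Lambda$ that appear below. Suppose that $V$ and $v$ violate \eqref{cut}. The plan is to show that this medium can be modified in many ways, while each modified medium has few possible origins.

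\emph{Step 1: the source may be taken in a small family.} Put $u=Gv$. We have $\sum_V|P_ju_j|^2\le C\Lambda^2N$. Hence on at least $cn^{-6}N$ sites of $V$,
\begin{equation}\label{big}
\tfrac12n^{-3}\Lambda\le|P_ju_j|\le Cn^3\Lambda .
\end{equation}
Since $\Xi_j\le n^3$, the entries in row $j$ of $Z$ with norm above $h$ have total norm at most $n^3$. The squared norms of the other entries add up to at most $n^3h$. So $|P_ju_j|\lesssim1+\sqrt{hN}$, and \eqref{big} forces $hN\gtrsim\Lambda^2$. Also $\|u\|^2\le C\Lambda N/h$, by \eqref{bessel} and \eqref{ZV}.

We sparsify $v$ by Maurey's sampling method. Keep each $v_l$ independently with probability $q_0=h\Lambda^{-3/2}$, and multiply it by $1/q_0$. Call the result $\tilde v$, and put $\tilde u=G\tilde v$. On average over this sampling,
\[
|\operatorname{supp}\tilde v|\le q_0N,\qquad|P_j(\tilde u-u)_j|\lesssim1+\sqrt{h/q_0}\lesssim\Lambda^{3/4},\qquad\|\tilde v\|^2+\|\tilde u\|^2\lesssim\Lambda^{3/2}N/h .
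\]
The last bound uses Lemma~\ref{l.loc} b). By Markov's inequality some sample satisfies these bounds up to constants, the middle one on half of the sites in \eqref{big}.

Put $w_l=(T_{ll}-\zeta_l)^{-1}\tilde v_l$, so that $|w_l|\le M|\tilde v_l|$. Then $G(-\sum_l\Gamma_lw_l)=\tilde u-w$, which agrees with $\tilde u$ off the support of $\tilde v$. Multiply this source by $8n^3/\Lambda$, and round each of its terms to precision $e^{-Cn}$. By \eqref{sing}, the set $\Gamma_l\{|w|\le e^{Cn}\}$ has a net of this precision with at most $e^{Cn^3}$ points. The rounded source $f$ thus lies in a family $\mathcal F$, independent of the $t_j$, with
\begin{equation}\label{entropy}
\log|\mathcal F|\lesssim q_0N=\Lambda^{-3/2}hN .
\end{equation}
Rename $u=Gf$. Discard the support of $\tilde v$ and the sites where $|u_j|^2>1/h$; both sets are negligible. We obtain $V_1\subset V_0$, of prescribed cardinality $N_1=\lceil cn^{-6}N\rceil$, such that
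\begin{equation}\label{Ef}
\|Z_{V_1}\|\le C\Lambda,\qquad\|u\|^2\lesssim\Lambda^{-1/2}N/h,\qquad|P_ju_j|\ge1\ \text{ and }\ |\Theta_ju_j|\lesssim1\ \text{ on }V_1 .
\end{equation}
Fix $f\in\mathcal F$, and let $\mathcal E_f$ be the event that such a set $V_1$ exists.

\emph{Step 2: many weakly coupled subsets.} Put $q=h\Lambda^{-5/4}$ and $p=\lfloor qN_1/2\rfloor$, so that $p\gtrsim\Lambda^{3/4}$. Call $S\subset V_1$ \emph{admissible} if $|S|=p$ and $\|Z_S^{\rm off}\|\le h\Lambda^{-1/20}$. We claim that on $\mathcal E_f$ there are at least $\frac12q^{-p}$ admissible sets.

Call an off-diagonal entry large if its norm exceeds $h\Lambda^{-1/16}$. A row has at most $n^3\Lambda^{1/8}/h$ large entries, of total norm at most $n^3\Lambda^{1/16}$. Deleting them from $Z^{\rm off}_{V_1}$ leaves a matrix $Z^\flat$ of norm at most $C\Lambda$. Its blocks have bounded Hilbert--Schmidt norms. Up to an error $h^2$, it therefore acts in dimension $e^{Cn}$.

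Let $S_0$ contain each site of $V_1$ independently with probability $q$. By Lemma~\ref{l.sample}, the mean of $\|Z^\flat_{S_0}\|^2$ is
\[
\lesssim q^2\Lambda^2+qh+h^2\Lambda^{-1/8}\lesssim h^2\Lambda^{-1/8}.
\]
The mean number of large entries within $S_0$ is $\lesssim q^2N_1\Lambda^{1/8}/h\lesssim p\Lambda^{-9/8}$. Remove the sites carrying them. We see that $S_0$ contains an admissible set with probability at least $1/2$. It contains a given set of size $p$ with probability $q^p$, so the claim follows.

\emph{Step 3: tuning an admissible set.} Let $S$ be admissible. Take $t_j'\in t_j^*+[C_0h,2C_0h]$ for $j\in S$, and leave the other sites unchanged. Then $u'=G'f$ satisfies $u'=u+G1_Ssu'$. Write $u_j'=h^{-1}\Theta_jy_j$ for $j\in S$. Multiplying the equation at $j$ by $\Theta_j$ gives
\[
B_jy_j-h^{-1}(Z_S^{\rm off}sy)_j=\Theta_ju_j,\qquad B_j=G_{jj}\Big[\frac{\sigma_j-\zeta_j'}hP_j+(\Sigma_j-\zeta_j')P_j^\perp\Big].
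\]
The operators $B_j^{\pm1}$ are bounded and commute with $P_j$. By \eqref{Ef},
\[
\|y\|\lesssim\sqrt p,\qquad\|y-B^{-1}\Theta1_Su\|\lesssim\Lambda^{-1/20}\sqrt p .
\]
So $|P_jy_j|\ge c$, and hence $|u_j'|\ge c/h$, at all but $p/n$ sites of $S$. Also $\|G\Theta1_S\|\le C$ by \eqref{bessel}, so
\[
\|u'\|^2\lesssim\|u\|^2+p/h^2\lesssim\Lambda^{-1/2}N/h .
\]
The set $W=\{j:|(G'f)_j|\ge c/h\}$ is determined by the new medium. We have shown that
\begin{equation}\label{W}
|W|\le N_2,\qquad|S\setminus W|\le p/n,
\end{equation}
for a deterministic integer $N_2$ with $p\le N_2\lesssim\Lambda^{-1/2}hN$.

\emph{Step 4: double counting.} In any medium, the number of sets $S\subset Q$ of size $p$ satisfying \eqref{W} is at most $N^{p/n}(eN_2/p)^p\le(CN_2/p)^p$. For each fixed $S$, resampling the $t_j$, $j\in S$, preserves the law. The tuning of Step 3 occurs with probability at least $(ch)^p$. Summing over $S$ gives
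\[
\PP(\mathcal E_f)\cdot\tfrac12q^{-p}(ch)^p\le(CN_2/p)^p .
\]
Since $qN_2/(hp)\lesssim\Lambda^{-1/2}$, we get $\PP(\mathcal E_f)\le e^{-p}$. By \eqref{entropy}, $\log|\mathcal F|\lesssim\Lambda^{-1/4}p$. The union of the events $\mathcal E_f$ thus has probability at most $e^{-p/2}\le e^{-n}$.
\end{proof}

\section{Proof of the delocalization results}\label{s.proof}

We first show that \eqref{absurd} forces the long-range coupling \eqref{FR} to vanish at complex frequencies. We then contradict this in each model.

\subsection{From the real axis to complex frequencies}
Let $\varpi_j(z)$ be the harmonic measure of $\R\setminus K_j$ seen from $z\in\C^+$. For any $K\subset I$, the harmonic measure of $\R\setminus K$ seen from $\lambda+ih$ is greater than $1/4$ whenever
\begin{equation}\label{quarter}
\dist(\lambda,K)\ge h/2\qquad\text{or}\qquad h\ge h_0/8 .
\end{equation}
In particular, $\varpi_j(z)\le1/4$ implies $z\in U_j$. With $b$ from Proposition~\ref{p.norm}, put
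\[
\gamma=4(b+2),\qquad\delta_0=1/(16\gamma).
\]

\begin{proposition}\label{p.carl}
Let $O\subset\C^+$ be compact, and let $f_1,f_2$ have disjoint supports. There is a sequence $R\to\infty$ along which $\E|F_R(z_0,e)|\to0$ for every $z_0\in O$ and every bounded random sequence $e$ such that
\[
e_j\in\Ran P_j(z_0)\ \text{ if }\varpi_j(z_0)\le\delta_0,\qquad e_j=0\ \text{ otherwise}.
\]
\end{proposition}

\begin{proof}
Let $n_0$ be large, $h_*=2^{-2(d+1)n_0}$, $n_0\le n\le2n_0$ and $R=2^n$. Let $Q$ be the set of sites occurring in \eqref{FR}, so that $N=|Q|\le CR^d$.

\emph{Step 1: trimming the sets $K_j$.} Consider the dyadic intervals $\mathcal I$ within distance $1$ of $I$, with $h_*\le|\mathcal I|\le h_0/2$. For each, choose a deterministic $z_{\mathcal I}\in\mathcal I+i|\mathcal I|$ at which $\E\,\Xi_0$ is at most its average on that segment. Let $V_{\mathcal I}$ be given by Proposition~\ref{p.norm} at $z_{\mathcal I}$, and be empty on the exceptional event.

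Obtain $K_j'$ from $K_j$ by removing the tripled interval $3\mathcal I$ whenever $z_{\mathcal I}\in U_j$ and $j\notin V_{\mathcal I}$. By Markov's inequality and Proposition~\ref{p.pairs},
\[
\E\sum_{j\in Q}|K_j\setminus K_j'|\le CN\sum_{\mathcal I}|\mathcal I|\big(n^{-2}+n^{-3}\E\,\Xi_0(z_{\mathcal I})\big)\le CN/n .
\]
Let $\varpi_j'$ be the harmonic measure of $\R\setminus K_j'$. Put $e_j'=e_j$ if $\varpi_j'(z_0)\le2\delta_0$, and $e_j'=0$ otherwise. On average at most $CN/n$ sites are changed. Since $G(z_0)$ is bounded,
\begin{equation}\label{trim}
\E|F_R(z_0,e)-F_R(z_0,e')|\le Cn^{-1/2}.
\end{equation}

\emph{Step 2: a bound at every height.} Let $\vartheta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $z=\lambda+ih$ with $h\ge h_*$ put
\[
\chi_j(z)=\vartheta\big(\dist(\lambda,K_j')/h\big)\,\vartheta(4h/h_0),\qquad V(z)=\{j\in Q:\chi_j(z)\ne0\}.
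\]
Then $|\nabla\chi_j|\le C/h$. We claim that
\begin{equation}\label{every}
\big\|\big(P_j(z)G_{jl}(z)P_l(z)\big)_{j,l\in V(z)}\big\|\le Cn^b .
\end{equation}
Take $\mathcal I\ni\lambda$ with $|\mathcal I|/2<h\le|\mathcal I|$. If $j\in V(z)$, some point of $K_j'\cap3\mathcal I$ has both $z$ and $z_{\mathcal I}$ in its triangle. That point was not removed, so $j\in V_{\mathcal I}$. By Lemma~\ref{l.loc} d), $\Theta_j(z_{\mathcal I})^{-1}P_j(z)$ is bounded. Moreover, with $G_{\mathcal I}=G(z_{\mathcal I})$,
\[
G(z)=G_{\mathcal I}+(z-z_{\mathcal I})\,G_{\mathcal I}\big[a+(z-z_{\mathcal I})aG(z)a\big]G_{\mathcal I},
\]
and the bracket is bounded. So \eqref{every} follows from $\|Z_{V_{\mathcal I}}\|\le n^b$ and \eqref{bessel}.

\emph{Step 3: the Carleman formula.} We use the classical device of a quenching function \cite{Ai}, with a different function at each site. Let $W_j$ be holomorphic in $\C^+$ with real part $\varpi_j'$. Set
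\begin{gather*}
v_j(z)=\chi_j(z)\,n^{-\gamma(W_j(z)-W_j(z_0))}P_j(z)e_j',\\
F(z)=R^{-d}\sum_{j,l}f_1(j/R)f_2(l/R)\ v_j(z)\cdot G_{jl}(z)v_l(z).
\end{gather*}
By \eqref{quarter}, $v_j(z_0)=e_j'$. Everywhere $|v_j|\le Cn^{2\gamma\delta_0}=Cn^{1/8}$. Where $\nabla\chi_j\ne0$ we have $\varpi_j'\ge1/4$. Thus $\bar\partial v_j$ lies in $\Ran P_j(z)$ and has norm at most $Cn^{1/8-\gamma/4}/h$. By \eqref{every},
\[
|\bar\partial F|\le Cn^{b+1/4-\gamma/4}/h=Cn^{-7/4}/h .
\]
The function $F$ is Lipschitz with bounded support in $\{h\ge h_*\}$. The Cauchy--Pompeiu formula gives
\begin{equation}\label{pomp}
|F_R(z_0,e')|=|F(z_0)|\le C\int|F(\lambda+ih_*)|\,d\lambda+Cn^{-3/4}.
\end{equation}

\emph{Step 4: choice of the scale.} Only pairs with $cR\le|j-l|\le CR$ occur in $F$. At height $h_*$ we have $\|Z_{jl}\|\le\varphi(\|Z_{jl}\|)+h_*$, and $R^dh_*\le2^{-n}$. By stationarity, \eqref{trim} and \eqref{pomp},
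\[
\E|F_R(z_0,e)|\le Cn^{1/4}\alpha_n+Cn^{-1/2},\qquad\alpha_n:=\int\E\!\!\sum_{cR\le|l|\le CR}\!\!\varphi\big(\|Z_{0l}(\lambda+ih_*)\|\big)\,d\lambda .
\]
Proposition~\ref{p.pairs} gives $\sum_{n=n_0}^{2n_0}\alpha_n\le C\sqrt{n_0}$. So for some $n$, independent of $z_0$ and $e$, we have $\alpha_n\le Cn_0^{-1/2}$. For this $n$, $\E|F_R(z_0,e)|\le Cn_0^{-1/4}$.
\end{proof}

\subsection{End of the proofs}
By Fatou's theorem, $\varpi_0(\lambda+ih)\to0$ as $h\to0$ for almost every $\lambda\in K_0$. Since $\E|K_0|>0$, there is a point of $\C^+$ where $\varpi_0\le\delta_0/2$ on an event $\mathcal A_0$ of positive probability. By Harnack's inequality, on $\mathcal A_0$ we have $\varpi_0\le\delta_0$ throughout a fixed closed disc $O$. Let $\mathcal A_j$ be the shifted events.

\begin{proof}[Proof of Theorem \ref{t.main}]
Choose $z_0\in O$ for which Proposition~\ref{p.moment} holds. For some basis vector $\xi$, the vector $y_j=P_j(z_0)J_j^\xi$ is nonzero on a part of $\mathcal A_j$ of positive probability. On that part put $e_j=P_j(z_0)\bar y_j/|y_j|$, and put $e_j=0$ elsewhere. Where $e_j\ne0$ we have $e_j\cdot J_j^\xi=|y_j|$, so $\langle e\cdot J^\xi\rangle>0$.

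By Proposition~\ref{p.far}, for suitable $f_1,f_2$ with disjoint supports, $F_R(z_0,e)$ has a nonzero limit. This contradicts Proposition~\ref{p.carl}. Hence \eqref{absurd} is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.lattice}]
Here $P_j=1$ at tunable sites, and we take $e_j=1_{\mathcal A_j}$. Choose nonzero $f_1,f_2\ge0$ with disjoint supports, such that $\operatorname{supp}f_1-\operatorname{supp}f_2$ lies in the given cone. The functions $\E F_R(z,e)$ are holomorphic and bounded by $C/\Im z$. By Proposition~\ref{p.carl} and Vitali's theorem, they tend to zero on all of $\C^+$ along a sequence of $R$.

Put $g=(t-z)^{-1}$, so that $G=g-gTg+gTGTg$. The first term does not contribute to $F_R$. At $z=ih$ we have $-ihg_j\to1$ in $L^2(\PP)$ as $h\to\infty$. Hence, uniformly in $R\ge1$,
\[
\lim_{h\to\infty}h^2\,\E F_R(ih,e)=R^{-d}\sum_{j,l}f_1(j/R)f_2(l/R)\,T(j-l)\,\PP(\mathcal A_j\cap\mathcal A_l).
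\]
The right side must therefore tend to zero along our sequence. But $\PP(\mathcal A_j\cap\mathcal A_l)\to\PP(\mathcal A_0)^2>0$ as $|j-l|\to\infty$, and $T(j-l)\ge cR^{-d}$ in the sum. So the right side is bounded below by a positive constant. Hence \eqref{absurd} is false.
\end{proof}

\section{Appendix}

\begin{lemma}\label{l.count}
Let $A$ be self-adjoint on $\mathcal H$, $\|L\|_\HS\le1$ and $\gamma>0$. Let $n_l(A,L)$ be the largest number of points $z=\lambda+ih\in\C^+$ such that
\[
h\|\iota_l^*(A-z)^{-1}L\|_\HS\ge\gamma
\]
and the intervals $[\lambda-2h/\gamma,\lambda+2h/\gamma]$ are disjoint. Then $\sum_ln_l(A,L)\le C(\gamma)$.
\end{lemma}

\begin{proof}
The measure $m(S)=\|1_S(A)L\|_\HS^2$ has mass at most $1$. Put $g_z(s)=h/(s-z)$. At each of the points considered, $\int|g_z|^2dm\ge\gamma^2$. So each interval has mass at least $3\gamma^2/4$, and $n_l\le2/\gamma^2$.

It remains to count the sites with $n_l>0$. Put $\tau=(\gamma/2\pi)^2$. Partition $\R$ into $k\le C/\tau$ sets $S_i$, each a point or an open interval of mass at most $\tau$. The function $g_z$ is bounded by $1$ and has total variation $\pi$. In $L^2(m)$ it is therefore within $\pi\sqrt\tau=\gamma/2$ of a function bounded by $1$ and constant on each $S_i$.

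If $n_l>0$, it follows that $\sum_i\|\iota_l^*1_{S_i}(A)L\|_\HS\ge\gamma/2$. The sum of the squares is then at least $\gamma^2/(4k)$. Summed over $l$, these squares total at most $1$. So at most $4k/\gamma^2$ sites have $n_l>0$.
\end{proof}

The last lemma is a block version of a known estimate for random submatrices; compare \cite{RV}.

\begin{lemma}\label{l.sample}
Let $B=(B_{jl})$ be a block matrix with zero diagonal blocks and total dimension at most $e^n$, $n\ge1$. Suppose that $\|B_{jl}\|\le a_2$, and that the sum of $\|B_{jl}\|^2$ along each row and each column is at most $a_1^2$. Let $S$ contain each index independently with probability $q$. Then
\[
\E\|B_{SS}\|^2\le C\big(q^2\|B\|^2+nqa_1^2+n^2a_2^2\big).
\]
\end{lemma}

\begin{proof}
The matrix $B_{SS}$ is four times the average of $B_{S\cap W,\,S\setminus W}$ over all sets $W$ of indices. Hence $\E\|B_{SS}\|^2\le16\,\E\|B_{SS'}\|^2$, with $S'$ an independent copy of $S$.

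The matrix Chernoff inequality \cite[Theorem 5.1.1]{Tr} states that independent positive semidefinite matrices $Y_i$, of norm at most $y$ and dimension at most $e^n$, satisfy $\E\|\sum Y_i\|\le2\|\sum\E Y_i\|+ny$. Apply it to the rows, then to the columns, then to diagonal matrices:
\begin{gather*}
\E\|B_{SS'}\|^2\le2q\,\E\|B1_{S'}\|^2+n\,\E\max_j\sum_{l\in S'}\|B_{jl}\|^2,\\
\E\|B1_{S'}\|^2\le2q\|B\|^2+na_1^2,\qquad\E\max_j\sum_{l\in S'}\|B_{jl}\|^2\le2qa_1^2+na_2^2 .
\end{gather*}
These three bounds give the result.
\end{proof}

\end{document}
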